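\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Fun}{Fun}
\newcommand{\Fin}{\mathbf{Fin}}
\newcommand{\Disc}{\mathbf{Disc}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Unital operads and Milnor's exotic spheres}
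\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a homotopy sphere of dimension $4k-1\geq 7$ which bounds a parallelizable manifold has the same diagram of framed configuration spaces as the standard sphere, with no bound on the number of points. Thus neither factorization homology nor the limit of the embedding calculus tower distinguishes the $28$ homotopy $7$-spheres. The statement was known for each finite stage of the tower. The obstruction to passing to the limit is carried by a Pontryagin class. We remove it by combining the tensor product of unital operads with a Galois symmetry of the little $3$-disks operad.
\end{abstract}

\maketitle

\section*{Introduction}

The little disks operad $E_d$ is \emph{unital}: it has exactly one constant. Moerdijk \cite{Mo} showed that unital operads are modelled by presheaves on closed trees, and that their Boardman--Vogt tensor product gives a symmetric monoidal structure on the homotopy category. Much of the interest in maps between such presheaves comes from geometry. By work of Boavida de Brito and Weiss \cite{BW2}, the map $O(d)\to\Aut(E_d)$ governs how much of the smooth structure of a $d$-manifold can be read off from its configuration spaces. Our aim is to decide whether Milnor's exotic spheres can be recognized in this way.

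Let $\Disc$ be the topological category of finite disjoint unions of copies of $\R^d$ and smooth embeddings. A smooth $d$-manifold $M$ defines a presheaf
\[
\Emb_M=\Emb(-,M)
\]
on $\Disc$. Its values are the framed configuration spaces of $M$. It is all that the factorization homology of $M$ depends on \cite{AF}. It is also all that embedding calculus sees: the $r$-th stage $T_r\Emb(M,N)$ is the derived space of maps $\Emb_M\to\Emb_N$ on the subcategory $\Disc_r$ of objects with at most $r$ components, for $r\leq\infty$ \cite{BW1}. How much of $M$ this presheaf retains is a basic question in both theories; see \cite{Ku} for a survey.

Knudsen and Kupers \cite{KnKu} found that embedding calculus misses exotic smooth structures in dimension $4$, but detects certain exotic spheres in higher dimensions. Krannich, Kupers and Mezher \cite{KKM} determined, for $d\not\equiv1\pmod 4$, which homotopy spheres are detected on $\Disc_r$ for some finite $r$. They are those outside the Kervaire--Milnor group $bP_{d+1}$ of boundaries of parallelizable manifolds. This leaves the question whether the presheaf itself detects the spheres in $bP_{d+1}$. We prove that it does not (Theorem \ref{main}).

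\medskip
\noindent\textbf{Theorem.} \emph{Let $\Sigma$ be a homotopy sphere of dimension $d\geq7$, with $d\not\equiv1\pmod 4$. The presheaves $\Emb_\Sigma$ and $\Emb_{S^d}$ are equivalent if and only if $\Sigma$ bounds a parallelizable manifold. In that case $\Emb_{M\#\Sigma}\simeq\Emb_M$ for every smooth $d$-manifold $M$.}
\medskip

In particular, factorization homology is not a complete invariant of closed simply connected smooth manifolds in high dimensions.

The proof uses the result of \cite{KKM} at finite stages, but the passage to the limit is not formal. For $d=4k-1$ the group $\pi_dO(d)$ has rank one, detected by the Pontryagin class $p_k$. The kernels of its maps to $\pi_d$ of the automorphism groups of the truncations of $E_d$ form a descending chain. The obstruction lies in $\varprojlim^1$ of this chain, which is uncountable unless the chain stabilizes. We show that it does stabilize. More generally, for $n\geq2k+3$ the image of $\pi_{4k-1}SO(2k+1)$ in $\pi_{4k-1}\Aut(E_n)$ is finite, so that $p_k$ is not pulled back from $B\Aut(E_n)$ (Theorem \ref{pont}). For results on a fixed truncation, see \cite{Ku}.

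The method goes back to Sullivan's proof of the Adams conjecture \cite{Su}. After $p$-completion, a Galois automorphism of $E_3$ turns a rotation into its $\lambda$-th power. By means of the tensor product, this automorphism acts on $E_n$ along any three-dimensional subspace of $\R^n$, and all these actions are homotopic. We apply it once along a subspace which is rotated and once along a subspace which is fixed, and compare the results. Galois actions on the completed operads $E_n$ are due to Boavida de Brito and Horel \cite{BH}, who also use additivity; see \cite{BHK} for configuration categories of varieties. We give a direct construction because we need its relation to rotations.

The paper has six sections. Section \ref{s1} sets up the tensor product and its relation to $p$-completion. Section \ref{s2} treats the tower of truncations obtained from closed trees. The Galois symmetry is constructed in Section \ref{s3} and applied to Pontryagin classes in Section \ref{s4}. Section \ref{s5} attaches an obstruction class to a homotopy sphere, and Section \ref{s6} proves the theorem. In dimensions $d\equiv1\pmod 4$ we do not decide whether the Kervaire sphere is detected. We only show that if it is, then it is detected at a finite stage.

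We use the language of $\infty$-categories as in \cite{Lu}. Mapping spaces, limits of spaces and categories of sheaves are always derived.

\section{Reduced operads and their tensor product}\label{s1}

By an operad we mean an $\infty$-operad. It is \emph{reduced} if it has one colour and its spaces of nullary and unary operations are contractible. By \cite{Mo}, reduced operads can be viewed as closed dendroidal spaces satisfying the Segal condition. We write $\otimes$ for the Boardman--Vogt tensor product, which is the same in the dendroidal model and in Lurie's \cite{HM}. A tensor product of reduced operads is reduced \cite{SY}.

We use the following variant of Steiner's model \cite{St} for the little disks operad. For an inner product space $V$, a point of $E_V(r)$ is an $r$-tuple of paths of embeddings $V\to V$ which start at the identity and end at embeddings with disjoint images. Composition is pointwise in the path parameter, and $O(V)$ acts by conjugation. We put $E_n=E_{\R^n}$.

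Products of embeddings define a pairing of $E_V$ and $E_W$ into $E_{V\oplus W}$, natural for isometries. Identify $\R^n$ with an open cube. Then the paths of rectilinear embeddings form an equivalent suboperad, which maps by an equivalence to the little cubes operad, compatibly with the pairings. The additivity theorem \cite[5.1.2.2]{Lu} therefore gives an $O(V)\times O(W)$-equivariant equivalence
\begin{equation}\label{add}
E_V\otimes E_W\simeq E_{V\oplus W}.
\end{equation}

For a prime $p$, let $L_p$ be localization of spaces at $\F_p$-homology. On nilpotent spaces this is $p$-completion. It preserves finite products, so it can be applied to a reduced operad in each arity.

\begin{lemma}\label{tensor}
Let $P\to P'$ be a map of reduced operads which is an $\F_p$-homology isomorphism in each arity. Then so is $P\otimes Q\to P'\otimes Q$, for every reduced operad $Q$.
\end{lemma}

\begin{proof}
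Let $\mathcal S$ be the category of symmetric sequences of $\F_p$-chain complexes, with the Day convolution product. The restriction functor $\Alg_{P'}(\mathcal S)\to\Alg_P(\mathcal S)$ is symmetric monoidal. It is an equivalence, because both sides are monadic over $\mathcal S$ and the map of monads is an equivalence. Passing to $Q$-algebras gives an equivalence $\Alg_{P'\otimes Q}(\mathcal S)\to\Alg_{P\otimes Q}(\mathcal S)$ over $\mathcal S$. Hence the free algebras agree. The free $(P\otimes Q)$-algebra on one generator in arity $1$ is the sequence $C_*((P\otimes Q)(r);\F_p)$, and the lemma follows.
\end{proof}

For an orthogonal decomposition $V=U\oplus U'$, the lemma and (\ref{add}) give $L_p(L_pE_U\otimes E_{U'})\simeq L_pE_V$. So we obtain a homomorphism
\begin{equation}\label{ext}
\Aut(L_pE_U)\times O(U')\longrightarrow\Aut(L_pE_V).
\end{equation}
It extends the action of $O(U)\times O(U')$ and is natural for isometries of the pair $(V,U)$.

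We also need configuration categories \cite[Sections 3 and 7]{BW2}. For a manifold $X$, the category $\con(X)$ lies over the category $\Fin$ of finite sets. An object over $S$ is a point $x\in\Conf_S(X)$. A morphism $x\to x'$ over $f\colon S\to S'$ is an exit path from $x'\circ f$ to $x$ in $X^S$, stratified by its diagonals. We view a category over $\Fin$ as the presheaf which assigns to each string $S_0\to\dots\to S_m$ its space of lifts.

A reduced operad $P$ has a configuration category $\con(P)$ as well. Its value on a string is the product of $P(S_m)$ and the spaces of operations indexed by the fibres of the maps in the string. The functor $P\mapsto\con(P)$ is fully faithful, and $\con(E_V)\simeq\con(V)$ compatibly with isometries \cite[Section 7]{BW2}. In particular, $\con(L_pE_V)$ is obtained by applying $L_p$ to $\con(V)$ string by string.

\section{The tower of truncations}\label{s2}

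For reduced operads $P$ and $Q$, let $\Map_r(P,Q)$ be the space of maps between their restrictions to closed trees whose vertices have at most $r$ inputs. By \cite{We}, it is also the space of maps $\con_r(P)\to\con_r(Q)$ over $\Fin$, where the subscript denotes the part over sets with at most $r$ elements.

G\"oppl and Weiss \cite{GW} prove that $\Map(P,Q)=\varprojlim_r\Map_r(P,Q)$, and that for $r\geq2$ the map $\Map_r(P,Q)\to\Map_{r-1}(P,Q)$ is a base change of
\begin{equation}\label{layer}
[P(r),Q(r)]\longrightarrow[\partial P(r),Q(r)]\times_{[\partial P(r),Q^-(r)]}[P(r),Q^-(r)].
\end{equation}
The space $\Map_1(P,Q)$ is contractible. In (\ref{layer}), brackets denote spaces of $\Sigma_r$-equivariant maps, and $Q^-(r)$ is the limit of the $Q(I)$ over proper subsets $I\subset\{1,\dots,r\}$. For $P=E_n$, the map $\partial P(r)\to P(r)$ is the inclusion of the boundary of the Fulton--MacPherson space, a compact manifold with free $\Sigma_r$-action.

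For $n\geq3$ and $i\geq1$, define abelian groups
\[
A_{i,r}(n)=\pi_i(\Map_r(E_n,E_n),\mathrm{id}).
\]
The rational part of the next proposition is also in \cite{KK}.

\begin{proposition}\label{fg}
The groups $A_{i,r}(n)$ are finitely generated. Replacing the target $E_n$ by $L_pE_n$, or by its rationalization $E_n^\Q$, replaces them by $A_{i,r}(n)\otimes\Z_p$, respectively $A_{i,r}(n)\otimes\Q$.
\end{proposition}

\begin{proof}
Call a map $Y\to Y'$ good if each component of $Y$ is nilpotent of finite type and maps to the corresponding component of $Y'$ by a $p$-completion. Good maps are closed under pullbacks. This follows from the long exact sequence of homotopy groups and the exactness of completion on finitely generated nilpotent groups \cite{MP}.

The pair $(E_n(r),\partial E_n(r))$ consists of finitely many free $\Sigma_r$-cells. So (\ref{layer}) builds $\Map_r(E_n,Q)$ from the spaces $Q(j)$, $j\leq r$, by finitely many pullbacks, naturally in $Q$. The maps $E_n(j)\to L_pE_n(j)$ are good, since $E_n(j)$ is simply connected of finite type. This proves the $p$-adic statement. The rational one is proved in the same way.
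\end{proof}

Write $B_p(n)$ for the universal cover of $B\Aut(L_pE_n)$. The group $\pi_0\Aut(L_pE_n)$ acts on it. Since $\varprojlim^1$ vanishes on towers of finitely generated $\Z_p$-modules, the proposition gives
\begin{equation}\label{padic}
\pi_{i+1}B_p(n)=\varprojlim_rA_{i,r}(n)\otimes\Z_p\qquad(i\geq1).
\end{equation}
Thus $B_p(n)$ is simply connected with $p$-complete homotopy groups, and is therefore $L_p$-local.

We take one calculation from Fresse, Turchin and Willwacher \cite[Corollary 5 and the discussion after it]{FTW}. For $i\geq1$, the group $\pi_i\Map(E_n,E_n^\Q)$ at the canonical map is the $i$-th homology of Kontsevich's graph complex. The part of loop order one lies in the degrees $n-j$ with $j\geq1$ and $j\equiv2n+1\pmod 4$. The part of loop order $g\geq2$ lies in degrees at least $g(n-3)+2$.

\begin{corollary}\label{finite}
Suppose that $1\leq i<2n-4$, and that $i$ is not of the form $n-j$ with $j\geq1$ and $j\equiv2n+1\pmod 4$. Then $\varprojlim^1_rA_{i,r}(n)=0$.
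\end{corollary}

\begin{proof}
The group $\pi_i\Map(E_n,E_n^\Q)$ is zero, and it surjects onto $\varprojlim_rA_{i,r}(n)\otimes\Q$. A tower of finite-dimensional vector spaces with zero limit is pro-zero. So $A_{i,s}(n)\to A_{i,r}(n)$ has finite image for $s$ large compared to $r$, and the tower is Mittag-Leffler.
\end{proof}

\section{A Galois symmetry of $E_3$}\label{s3}

Fix a prime $p$. Let $\mu\subset U(1)$ be the discrete group of roots of unity of $p$-power order. It acts by rotations on $X=\C\times\R$. Put $\Gamma=\mu\rtimes\Aut(\C)$, where $\Aut(\C)$ is the group of field automorphisms.

\begin{proposition}\label{galois}
The action of $\mu$ on $L_pE_3$ extends to an action of $\Gamma$.
\end{proposition}

We will recover $\con(L_pE_3)$ from categories of sheaves on which $\Gamma$ acts. For a space $Y$, let $D(Y)$ be the derived category of sheaves of $\F_p$-vector spaces. For a partition $\pi$ of a finite set $S$, let $\Delta_\pi\subset X^S$ be the corresponding diagonal, and let $\one_\pi\in D(X^S)$ be the constant sheaf on it.

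Let $\cD_S$ be the thick subcategory generated by all the $\one_\pi$. Let $\cN_S\subset\cD_S$ be the one generated by those with $\Delta_\pi\neq X^S$. Intersections and inverse images of diagonals are diagonals. So $\cD_S$ is symmetric monoidal, and for $f\colon S\to S'$ pullback along $X^{S'}\to X^S$ gives a symmetric monoidal functor $f^\dagger\colon\cD_S\to\cD_{S'}$.

\begin{lemma}\label{act}
The action of $\mu$ on the functor $S\mapsto\cD_S$ extends to an action of $\Gamma$ which preserves the subcategories $\cN_S$.
\end{lemma}

\begin{proof}
Let $P_S$ be the finite poset of cells into which the hyperplanes $t_a=t_b$ cut $\R^S$, with the quotient topology. Consider the symmetric monoidal functors
\[
\Fun\bigl(P_S,D^b_c(\mathbb A^S_{\C,\text{\'et}};\F_p)\bigr)\longrightarrow\Fun(P_S,D(\C^S))=D(\C^S\times P_S)\longrightarrow D(\C^S\times\R^S).
\]
They are natural in $S$ and equivariant for $\mu$. The first is fully faithful by the comparison theorem for \'etale cohomology \cite[XVI]{SGA}.

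The second is pullback along the quotient map $\varphi$, and we check that $G\to\varphi_*\varphi^*G$ is an equivalence. Every $G$ is a finite extension of external products of a sheaf $H$ on $\C^S$ with the constant sheaf on a closed cell $\bar c$. The open star of a cell $c'$ meets $\bar c$ in a convex set, which is non-empty exactly when $c'\subset\bar c$. So the sections of $\varphi^*G$ over the product of an open set $W$ with this star are $H(W)$ if $c'\subset\bar c$, and zero otherwise. These are also the sections of $G$.

Each $\Delta_\pi$ is the product of a diagonal in $\mathbb A^S$ and a closed union of cells. So $\cD_S$ is a full subcategory of the category on the left. The group $\Gamma$ acts on the schemes $\mathbb A^S_\C$, naturally in $S$, and preserves their diagonals. It therefore acts on the category on the left and preserves each $\one_\pi$.
\end{proof}

Let $K=\overline{\F}_p$. A \emph{point} of $\cD_S$ is an exact symmetric monoidal functor from $\cD_S$ to $K$-chain complexes. Morphisms of points are monoidal natural transformations. Call a point \emph{generic} if it vanishes on $\cN_S$. Write $j\colon\Conf_S(X)\to X^S$ for the inclusion, and $\Map_K$ for maps of $E_\infty$-algebras over $K$.

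\begin{lemma}\label{points}
The sheaf $j_*\one$ lies in $\cD_S$. Moreover:
\begin{enumerate}
\item[(a)] The generic points of $\cD_S$ form the space $\Map_K(C^*(\Conf_S(X);K),K)$.
\item[(b)] For any point $\eta$, the morphisms from $\eta$ to a variable generic point form the space $\Map_K(\eta(j_*\one),K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The fibre of $\one\to j_*\one$ is the local cohomology sheaf along the union of the proper diagonals. By Mayer--Vietoris it is a finite colimit of local cohomology sheaves along proper diagonals $\Delta_\pi$. These are shifts of the $\one_\pi$, since $\Delta_\pi$ is a linear subspace. So this fibre lies in $\cN_S$.

It follows that $L=j_*j^*$ is a localization of $\cD_S$ with kernel $\cN_S$, compatible with tensor products. The category of local objects is generated by its unit. Hence it is the category of perfect modules over $A=C^*(\Conf_S(X);\F_p)$.

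Now consider exact \emph{lax} symmetric monoidal functors from $\cD_S$ to $K$-chain complexes. Those which vanish on $\cN_S$ form a reflective subcategory, with reflection $\eta\to\eta L$. They are the exact lax monoidal functors on perfect $A$-modules. Evaluation at the unit identifies these with $E_\infty$-algebras $B$ over the smash product $A\wedge K$. Such a functor is strongly monoidal exactly when $K\to B$ is an equivalence.

So the generic points form the space of maps of $E_\infty$-rings $A\to K$. This is the space in (a), because the space of $E_\infty$-maps $\F_p\to K$ is contractible. For (b), the functor $\eta L$ corresponds to the algebra $B=\eta(j_*\one)$. A morphism from $\eta$ to a generic point is thus a $B$-algebra $B'$ for which $K\to B'$ is an equivalence, that is, a $K$-algebra map $B\to K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{galois}]
Define a category $\mathcal C$ over $\Fin$ as follows. Its objects over $S$ are the generic points $\omega$ of $\cD_S$. A morphism $\omega\to\omega'$ over $f$ is a morphism of points $\omega'f^\dagger\to\omega$. By Lemma \ref{act}, $\Gamma$ acts on $\mathcal C$.

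The sheaves in $\cD_S$ are constructible for the stratification by diagonals, so they define functors on the exit path category of $X^S$, naturally in $S$ \cite[A.9]{Lu}, \cite{PT}. Taking stalks and extending scalars to $K$ therefore gives a $\mu$-equivariant functor $\con(X)\to\mathcal C$ over $\Fin$. We claim that it is a $p$-completion on every string $S_0\to\dots\to S_m$.

Recall Mandell's theorem \cite{Ma}: for a simply connected space $Y$ of finite type, the evaluation map $Y\to\Map_K(C^*(Y;K),K)$ is a $p$-completion. With Lemma \ref{points}(a), this proves the claim for $m=0$.

For $m>0$, forget the first object of the string. For $\con(X)$, the fibre of this forgetful map is the space $Y$ of exit paths from a given point $y\in X^{S_0}$ to $\Conf_{S_0}(X)$. This is a product of configuration spaces of $\R^3$, hence simply connected of finite type. The stalk of $j_*\one$ at $y$ is $C^*(Y;\F_p)$, and an exit path acts on it by evaluation. By Lemma \ref{points}(b) and Mandell's theorem, the map to the corresponding fibre for $\mathcal C$ is a $p$-completion. The claim follows by induction and the five lemma.

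Thus $\mathcal C\simeq\con(L_pE_3)$, equivariantly for $\mu$. Since $\con$ is fully faithful on reduced operads, the action of $\Gamma$ transfers to $L_pE_3$.
\end{proof}

\begin{corollary}\label{circle}
Let $u\colon BU(1)\to B_p(3)$ classify the rotations, and let $\psi$ be the self-map of $BU(1)$ induced by $z\mapsto z^\lambda$, for an integer $\lambda$ prime to $p$. Then there is a $\sigma\in\pi_0\Aut(L_pE_3)$ with $\sigma\circ u\simeq u\circ\psi$.
\end{corollary}

\begin{proof}
Choose an element of $\Aut(\C)\subset\Gamma$ which conjugates each $\zeta\in\mu$ to $\zeta^\lambda$, and let $\sigma$ be its image. The two maps are then homotopic on $B\mu$. Since $B\mu\to BU(1)$ is an $\F_p$-homology isomorphism and $B_p(3)$ is $L_p$-local, they are homotopic on $BU(1)$.
\end{proof}

\section{Pontryagin classes have finite order}\label{s4}

In this section $k\geq1$ and $n\geq2k+3$. We put $G=SO(2k+1)\subset O(n)$.

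\begin{theorem}\label{pont}
\begin{enumerate}
\item[(a)] There is an integer $m\geq1$ which annihilates the image of $\pi_{4k-1}G$ in $A_{4k-1,r}(n)$ for all $r$ simultaneously.
\item[(b)] The image of $\pi_{4k-1}G$ in $\pi_{4k-1}\Aut(E_n)$ is finite. In particular, the class $p_k\in H^{4k}(BO(n);\Q)$ is not pulled back from $B\Aut(E_n)$.
\end{enumerate}
\end{theorem}

Let $T=U(1)^k$ be the maximal torus of $G$. Its normalizer is $N=\Sigma_k\wr O(2)=T\rtimes W$, where the Weyl group $W$ has order $2^kk!$. For an integer $\lambda$, the endomorphism $(t,w)\mapsto(t^\lambda,w)$ of $N$ induces self-maps of $BN$ and $BT$, both denoted $\psi$. Let $f\colon BG\to B_p(n)$ classify the action on $L_pE_n$. The proof of the theorem rests on two lemmas.

\begin{lemma}\label{torus}
If $\lambda$ is prime to $p$, then $f|_{BT}\circ\psi\simeq f|_{BT}$.
\end{lemma}

\begin{proof}
Take $\sigma$ as in Corollary \ref{circle}. By (\ref{ext}), each isometric embedding $\iota\colon\R^3\to\R^n$ turns $\sigma$ into an element $\sigma_\iota\in\pi_0\Aut(L_pE_n)$. Any two such embeddings differ by an element of $SO(n)$, and the corresponding automorphisms are conjugate by that element. As $SO(n)$ is connected, $\sigma_\iota$ does not depend on $\iota$. Call it $\bar\sigma$.

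As a representation of $T$ we have $\R^n=\C^k\oplus\R^{n-2k}$, with $n-2k\geq3$. First let the image of $\iota$ lie in $\R^{n-2k}$. Then $T$ acts only on its orthogonal complement, so (\ref{ext}) gives $\bar\sigma\circ f|_{BT}\simeq f|_{BT}$.

Next let the image of $\iota$ be the $i$-th copy of $\C$ plus a line in $\R^{n-2k}$. The $i$-th circle rotates this subspace, and the other circles act only on its complement. So (\ref{ext}) and Corollary \ref{circle} give $\bar\sigma\circ f|_{BT}\simeq f|_{BT}\circ\psi_i$, where $\psi_i$ raises the $i$-th coordinate to the power $\lambda$.

Hence $f|_{BT}\circ\psi_i\simeq f|_{BT}$ for each $i$, and $\psi=\psi_1\cdots\psi_k$.
\end{proof}

\begin{lemma}\label{weyl}
Let $R\subset\Q$ be a subring in which $|W|$ is invertible. Let $Y$ be a simply connected $R$-local space with finitely many non-zero homotopy groups. Two maps $BN\to Y$ are homotopic if their restrictions to $BT$ are.
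\end{lemma}

\begin{proof}
We have $\Map(BN,Y)=\Map(BT,Y)^{hW}$. Let $Z$ be the component of $\Map(BT,Y)$ containing the two restrictions. It is $W$-invariant. By induction on the Postnikov tower of $Y$, it is nilpotent and $R$-local, with finitely many non-zero homotopy groups.

The obstructions to connecting two points of $Z^{hW}$ lie in $H^i(W;\pi_iZ)$ for $i\geq1$. These vanish because $|W|$ is invertible. For $i=1$, apply this to the quotients of the lower central series of $\pi_1Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pont}]
Let $R$ be as in Lemma \ref{weyl}. The map $BN\to BG$ is an $R$-homology isomorphism, since $G/N$ is $R$-acyclic. So $\psi$ induces a self-map of the localization $BG_R$. It acts on $H^{2j}(BG;\Q)\subset H^{2j}(BT;\Q)$ by $\lambda^j$. Since the rational Hurewicz map of $BG$ is injective, $\psi$ acts on $\pi_{4k}BG\otimes R$ by $\lambda^{2k}$ whenever this group is torsion free. Assume that it is.

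Take for $Y$ the $R$-localization of the $4k$-th Postnikov section of $B_p(n)$. For $\lambda$ prime to $p$, the two lemmas show that $f\circ\psi\simeq f$ as maps $BG_R\to Y$. Therefore
\begin{equation}\label{weight}
(\lambda^{2k}-1)\,f_*(x)=0\quad\text{in }\pi_{4k}B_p(n)\otimes R,\qquad\text{for all }x\in\pi_{4k}BG.
\end{equation}

We use this twice. With $R=\Q$ and $\lambda=p+1$, it shows that $f_*(x)$ has finite order for every prime $p$. Now suppose that $p>2k+1$ and that $\pi_{4k}BG$ has no $p$-torsion, which excludes only finitely many primes. Take $R=\Z_{(p)}$ and let $\lambda$ be a primitive root modulo $p$. Then $\lambda^{2k}-1$ is a unit in $R$. By (\ref{padic}) the group $\pi_{4k}B_p(n)$ is already $p$-local, so $f_*(x)=0$.

As $\pi_{4k}BG$ is finitely generated, a single integer $m$ annihilates its image in $\pi_{4k}B_p(n)$ for all $p$. So for each $r$ and each $x$, the image of $mx$ in $A_{4k-1,r}(n)$ vanishes after tensoring with $\Z_p$, for all $p$. This group is finitely generated by Proposition \ref{fg}, so the image of $mx$ is zero. This proves (a).

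For (b), first let $n=2k+3$. Corollary \ref{finite} applies to $i=4k$. Indeed $4k<2n-4$, and $4k=n-j$ with $j\geq1$ would force $k=j=1$, whereas $2n+1\equiv3\pmod 4$. By the Milnor sequence, $\pi_{4k-1}\Aut(E_n)$ then injects into $\varprojlim_rA_{4k-1,r}(n)$, and (a) gives the result. Larger $n$ follow by tensoring with $E_{n-2k-3}$ and using (\ref{add}). The last assertion holds because $p_k$ is non-zero on $\pi_{4k}BG$.
\end{proof}

\begin{remark}
The theorem fails for $n=2k+1$. In that case $\pi_{4k-1}G$ already has infinite image in $\pi_{4k-1}$ of the space of self-equivalences of $E_n(2)\simeq S^{2k}$.
\end{remark}

\section{The obstruction attached to a homotopy sphere}\label{s5}

We now turn to manifolds, of a fixed dimension $d\geq7$. The link with operads is the following theorem of Boavida de Brito and Weiss. It consists of Theorems 1.1 and 1.4 of \cite{BW2} in their versions for the Taylor tower, which hold in every codimension; see Sections 1.4, 5, 6 and 8 there.

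\begin{theorem}[\cite{BW2}]\label{bw}
Let $M$ and $M'$ be smooth $d$-manifolds, and let $1\leq r\leq\infty$.
\begin{enumerate}
\item[(a)] There is a natural pullback square
\[
\xymatrix{
T_r\Emb(M,M')\ar[r]\ar[d]&\Map_\Fin(\con_r(M),\con_r(M'))\ar[d]\\
\mathrm{Bun}(TM,TM')\ar[r]&\mathrm{Sec}_r(M,M').}
\]
Here $\mathrm{Bun}$ is the space of bundle maps which are invertible on fibres. A point of $\mathrm{Sec}_r$ assigns continuously to each $x\in M$ a point $y\in M'$ and a map $\con_r(T_xM)\to\con_r(T_yM')$ over $\Fin$.
\item[(b)] There is a corresponding pullback square for manifolds with boundary, with all four spaces taken relative to a given diffeomorphism of collars.
\item[(c)] For $M=M'=D^d$ and the identity on a collar, the upper right corner of the square in \emph{(b)} is contractible.
\end{enumerate}
\end{theorem}

A homeomorphism $h\colon M\to M'$ defines a point in the upper right corner. The fibre of the top map over this point is the space of sections of a fibration $\mathcal L_r(h)\to M$. Its fibre over $x$ is the homotopy fibre of
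\[
\mathrm{Iso}(T_xM,T_{h(x)}M')\longrightarrow\Map_\Fin(\con_r(T_xM),\con_r(T_{h(x)}M'))
\]
over the map given by the germ of $h$. Over an open set where $h$ is a diffeomorphism, the derivative provides a section of $\mathcal L_\infty(h)=\varprojlim_r\mathcal L_r(h)$. At points of such a set, the fibre of $\mathcal L_r(h)$ is
\[
F_r=\mathrm{fib}\bigl(O(d)\to\Map_r(E_d,E_d)\bigr),
\]
taken over the identity. We have $F_\infty=\varprojlim_rF_r$.

Let $\Sigma$ be a homotopy $d$-sphere. Write $\Sigma=\Delta\cup D$ and $S^d=D^d\cup D$, where $D$ is a standard closed disc, so that $\partial\Delta$ is identified with $S^{d-1}$. By the $h$-cobordism theorem $\Delta$ is diffeomorphic to a disc. Coning then gives a homeomorphism $h\colon\Delta\to D^d$ which extends the identification of the boundaries and is a diffeomorphism on a collar.

Since $\Delta$ is contractible, the tower of fibrations $\mathcal L_r(h)$ is trivial over it. The section over $\partial\Delta$ therefore defines a class
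\[
a(\Sigma)\in\pi_{d-1}F_\infty,
\]
with images $a_r(\Sigma)\in\pi_{d-1}F_r$. The section of $\mathcal L_r(h)$ extends over $\Delta$ if and only if $a_r(\Sigma)=0$.

\begin{lemma}\label{down}
Let $r$ be finite. If $\Emb_\Sigma$ and $\Emb_{S^d}$ are equivalent on $\Disc_{r+1}$, then $a_r(\Sigma)=0$.
\end{lemma}

\begin{proof}
We remove a disc, as in the isotopy extension argument of \cite{KnKu}. The space $T_r\Emb_\partial(\Delta,D^d)$ is the space of maps of presheaves
\[
\Emb_\partial(-,\Delta)\longrightarrow\Emb_\partial(-,D^d)
\]
on the category of manifolds $U$ consisting of a collar $S^{d-1}\times[0,1)$ and at most $r$ copies of $\R^d$. Morphisms in this category are the identity near the boundary.

Gluing in $D$ defines a functor $U\mapsto U\cup D$ to $\Disc_{r+1}$, with a natural embedding of the interior $\mathring D$. By isotopy extension, $\Emb_\partial(U,\Delta)$ is the homotopy fibre of
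\[
\Emb(U\cup D,\Sigma)\longrightarrow\Emb(\mathring D,\Sigma)
\]
over the inclusion, naturally in $U$. The same holds for $D^d$ and $S^d$.

The given equivalence commutes with these restriction maps. The space $\Emb(\mathring D,S^d)\simeq O(d+1)$ has two components, which a reflection interchanges. After composing with a reflection if necessary, we can choose a path from the image of the inclusion $\mathring D\subset\Sigma$ to the inclusion $\mathring D\subset S^d$. Passing to homotopy fibres then gives a point of $T_r\Emb_\partial(\Delta,D^d)$.

Configuration categories are invariant under homeomorphism. So by Theorem \ref{bw}(c), the upper right corner of the square for $(\Delta,D^d)$ is contractible. By Theorem \ref{bw}(b), the space $T_r\Emb_\partial(\Delta,D^d)$ is then the space of extensions over $\Delta$ of the section of $\mathcal L_r(h)$. It is non-empty, so $a_r(\Sigma)=0$.
\end{proof}

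\begin{lemma}\label{up}
If $a(\Sigma)=0$, then $\Emb_{M\#\Sigma}\simeq\Emb_M$ for every smooth $d$-manifold $M$.
\end{lemma}

\begin{proof}
The manifold $M\#\Sigma$ is obtained by replacing a disc $D^d\subset M$ by $\Delta$. Extending $h$ by the identity gives a homeomorphism $H\colon M\#\Sigma\to M$. The derivative gives a section of $\mathcal L_\infty(H)$ outside $\Delta$, and it extends over $\Delta$ by hypothesis.

By Theorem \ref{bw}(a) we obtain a map $\Emb_{M\#\Sigma}\to\Emb_M$ which induces $H$ on configuration categories. Its value on $S\times\R^d$ is an $O(d)^S$-equivariant map. On homotopy orbits it is the equivalence $\Conf_S(M\#\Sigma)\to\Conf_S(M)$ induced by $H$. So it is itself an equivalence.
\end{proof}

\section{Milnor's spheres have the standard presheaf}\label{s6}

We can now pass from finite stages to the limit.

\begin{proposition}\label{limone}
For $d\geq7$ we have $\varprojlim^1_r\pi_dF_r=0$.
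\end{proposition}

\begin{proof}
There is an exact sequence of towers of abelian groups
\[
A_{d+1,r}(d)\longrightarrow\pi_dF_r\longrightarrow K_r\longrightarrow0,\qquad K_r=\ker\bigl(\pi_dO(d)\to A_{d,r}(d)\bigr).
\]
Since $d<d+1<2d-4$, Corollary \ref{finite} shows that $\varprojlim^1$ vanishes on the first tower, and hence on its image in the second. It remains to show that the descending chain of subgroups $K_r$ stabilizes.

If $d\not\equiv3\pmod 4$, then $\pi_dO(d)$ is finite and there is nothing to prove. If $d=4k-1$, then $k\geq2$ and hence $d\geq2k+3$. The image of $\pi_dSO(2k+1)$ has finite index in the finitely generated group $\pi_dO(d)$. By Theorem \ref{pont}(a), all the $K_r$ contain $m$ times this image. They therefore contain a common subgroup of finite index, and the chain stabilizes.
\end{proof}

\begin{theorem}\label{limit}
Let $\Sigma$ be a homotopy sphere of dimension $d\geq7$. If $\Emb_\Sigma$ and $\Emb_{S^d}$ are equivalent on $\Disc_r$ for every finite $r$, then $\Emb_{M\#\Sigma}\simeq\Emb_M$ for every smooth $d$-manifold $M$.
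\end{theorem}

\begin{proof}
By Lemma \ref{down}, all the classes $a_r(\Sigma)$ vanish. The Milnor sequence then places $a(\Sigma)$ in $\varprojlim^1_r\pi_dF_r$, which is zero by Proposition \ref{limone}. Now apply Lemma \ref{up}.
\end{proof}

The main theorem of Krannich, Kupers and Mezher \cite{KKM} states that, for $d\not\equiv1\pmod 4$, the presheaves $\Emb_\Sigma$ and $\Emb_{S^d}$ are equivalent on $\Disc_r$ for every finite $r$ if and only if $\Sigma\in bP_{d+1}$. Together with Theorem \ref{limit}, it gives the theorem of the introduction.

\begin{theorem}\label{main}
Let $\Sigma$ be a homotopy sphere of dimension $d\geq7$, with $d\not\equiv1\pmod 4$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\Sigma$ bounds a parallelizable manifold.
\item[(b)] $\Emb_\Sigma\simeq\Emb_{S^d}$ as presheaves on $\Disc$.
\item[(c)] $\Emb_{M\#\Sigma}\simeq\Emb_M$ for every smooth $d$-manifold $M$.\qed
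\end{enumerate}
\end{theorem}

The groups $bP_{4k}$ are non-trivial for all $k\geq2$, and $bP_8\cong\Z/28$ contains all homotopy $7$-spheres \cite{KM}. We close with two consequences in these dimensions.

\begin{corollary}
Let $d=4k-1\geq7$ and $\Sigma\in bP_{d+1}$.
\begin{enumerate}
\item[(a)] For every $\Disc$-algebra $A$ in a presentably symmetric monoidal $\infty$-category, there is an equivalence $\int_\Sigma A\simeq\int_{S^d}A$, natural in $A$.
\item[(b)] For every smooth manifold $M'$, we have $T_\infty\Emb(\Sigma,M')\simeq T_\infty\Emb(S^d,M')$. In particular $T_\infty\Emb(\Sigma,\R^{d+1})$ is non-empty, although an exotic $\Sigma$ does not embed in $\R^{d+1}$.
\end{enumerate}
\end{corollary}

\begin{proof}
The object $\int_\Sigma A$ is the colimit of $A$ weighted by $\Emb_\Sigma$. The space $T_\infty\Emb(\Sigma,M')$ is the space of maps from $\Emb_\Sigma$ to the presheaf $\Emb(-,M')$. So both depend only on $\Emb_\Sigma$. A homotopy sphere embedded in $\R^{d+1}$ bounds a contractible manifold, and is standard by the $h$-cobordism theorem.
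\end{proof}

\begin{corollary}
Let $M$ be a closed simply connected smooth manifold of dimension $4k-1\geq7$. If two homotopy equivalences $M_0\to M$ and $M_1\to M$ from closed smooth manifolds have the same normal invariant in $[M,G/O]$, then $\Emb_{M_0}\simeq\Emb_{M_1}$.
\end{corollary}

\begin{proof}
By the surgery exact sequence \cite{Br}, $M_1$ is diffeomorphic to $M_0\#\Sigma$ for some $\Sigma\in bP_{4k}$. Apply Theorem \ref{main}(c).
\end{proof}

\end{document}
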